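\documentclass{article}

\usepackage[margin=1.4in]{geometry}
\usepackage{natbib}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\marks}{\mathcal{M}}
\newcommand{\er}{{?}}

\title{Closing the Gap in Non-Interactive Simulation:\\ An Undecidability Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two parties observe the two halves of an unlimited stream of independent samples from a known source, and may not communicate. Which joint distributions can they approximate arbitrarily well? The version of this question with a gap, in which near misses may be misclassified, is known to be decidable. We show that the question itself is not. For one erasure source on thirteen symbols and one pair of finite output alphabets, the simulable rational targets form a $\Pi^0_1$-complete set. The proof has a parallel in probability logic, where independence and additivity together amount to arithmetic. Its main step is a rigidity theorem: three linear conditions on a target force the parties to compute an infinite decision list. Independent lists then span a grid, on which the parties must color a graph. We also show that the region of simulable targets can fail to be semialgebraic when the parties have only four and five outputs.
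\end{abstract}

\tableofcontents

\section{Introduction}

Whether one kind of correlation can be turned into another by local means is an old question in information theory. Alice sees $X_1,X_2,\dots$ and Bob sees $Y_1,Y_2,\dots$, where the pairs $(X_i,Y_i)$ are drawn independently from a \emph{source} $P$. Each produces one output. They would like the pair of outputs to follow a \emph{target} $Q$, with an error that vanishes as they use more samples. This is the problem of \emph{non-interactive simulation}.

Its study goes back to \cite{GK73}, \cite{Witsenhausen75} and \cite{Wyner75}, whose work covers the cases in which the source or the target is a perfectly shared bit. Maximal correlation and hypercontractivity give necessary conditions in general \citep{KA16}. No characterization of the simulable targets has been found; see \cite{STW20} for a survey.

\subsection{Why Ask for an Algorithm?}

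A useful characterization should at least tell us, given rational $P$ and $Q$, whether $P$ simulates $Q$. The obstacle is that the number of samples is unbounded.

The strongest general results overcome this obstacle at the price of a gap. \cite{GKS16} treated binary outputs, \cite{DMN18} treated all finite output alphabets, and \cite{GKR18} gave explicit bounds. Given $\delta>0$, these algorithms distinguish simulable targets from those at distance at least $\delta$ from every simulable target. This is the sense in which the literature calls the problem decidable. Running the algorithms with smaller and smaller $\delta$ eventually exposes any target that is not simulable, but it never confirms one that is. Decidability without a gap was left open.\footnote{The variant with an additional secrecy requirement is decidable without a gap \citep{BMNP22}.} We answer this question in the negative.

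\subsection{Independence as Arithmetic}

Our construction has a parallel in the work of \cite{IIMM23} on probability logic. They show that satisfiability is $\mathsf{NP}$-complete for languages that can only add probabilities. It becomes complete for the existential theory of the reals once a language can say that two events are independent. Their reduction needs very little: independence supplies products, disjointness supplies sums, and equalities between probabilities supply the tests.

All three ingredients are present in simulation. A target fixes the probabilities of finitely many events, and the independence of the samples lets the parties realize those probabilities as sums of products. But there is a difference. A formula mentions finitely many products, whereas nothing limits the number of samples. We exploit this with a probability $\gamma$ that satisfies an equation
\[
\gamma=\eta(1-\lambda)+\eta\lambda\,\gamma,
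\]
and that the parties can attain only by unfolding the equation forever, using one fresh sample at each step. The resulting sequence of samples serves as a copy of the natural numbers. Additivity lets us write on it, through the digits of a probability. An independence statement lets us multiply two such sequences into a grid.

\subsection{Overview of Results}

Our main result holds with the source and both output alphabets fixed.

\begin{theorem}\label{thm:main}
There are a rational source $P$ on alphabets of sizes $13$ and $14$, and finite output alphabets $\mathcal U$ and $\mathcal V$, such that the set of rational distributions on $\mathcal U\times\mathcal V$ that $P$ simulates is $\Pi^0_1$-complete. In particular, non-interactive simulation is undecidable.
\end{theorem}

We know of no earlier undecidability result for this problem. The analytic core is a rigidity theorem (Theorem~\ref{thm:rigid}), which holds uniformly in the number of samples and tolerates vanishing error. It also shows that a linear section of the simulable region can project onto a Cantor set (Corollary~\ref{cor:cantor}).

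Several components have precedents. Decision lists are classical extremal sets in discrete isoperimetry \citep{Harper64}. Our first lemma is a weak form of the theorem of \cite{FKN02}, which was extended to general product spaces by \cite{JOW15}. Improving approximate structure to exact structure is a familiar strategy in extremal combinatorics (e.g., \citealt{EKL19}). Finite statistics that certify an infinite self-similar object appear in quantum self-testing \citep{CS20}. Tilings were used to prove hardness for conditional independence by \cite{Li21} and \cite{Makowski24}, and coloring periodic graphs was shown undecidable by \cite{Burr84}. Finally, we hide a coloring by permuting the colors at random, as in \cite{GMW91}.

\subsection{Roadmap}

We define simulation, our source, and the decision lists that we call clocks in \S\ref{sec:defs}. In \S\ref{sec:clock} we show that a target can force the parties to run a clock. In \S\ref{sec:grid} we combine several clocks and prove Theorem~\ref{thm:main}. We draw some consequences in \S\ref{sec:summary} and close with open questions in \S\ref{sec:conclusion}.

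\section{Sources, Targets, and Clocks}\label{sec:defs}

This section fixes the problem and introduces the one source that we use throughout.

\subsection{Simulation}

\begin{definition}[Simulation]
Let $P$ be a distribution on a finite set $\mathcal X\times\mathcal Y$, and let $(X_i,Y_i)_{i\le n}$ be independent samples from it. In an \emph{$n$-sample strategy}, Alice computes $U\in\mathcal U$ from $X=(X_1,\dots,X_n)$ and private coins, and Bob computes $V\in\mathcal V$ from $Y=(Y_1,\dots,Y_n)$ and private coins. We say that $P$ \emph{simulates} a distribution $Q$ on the finite set $\mathcal U\times\mathcal V$ if there is a sequence of strategies, with any numbers of samples, along which the law of $(U,V)$ converges to $Q$.
\end{definition}

For fixed $n$, the law of $(U,V)$ is bilinear in the two parties' transition probabilities. Questions about it therefore belong to the decidable theory of the real field. For unbounded $n$ we have the following, which we need only for the upper bound in Theorem~\ref{thm:main}.

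\begin{fact}[\citealt{DMN18,GKR18}]\label{fact:gap}
From a rational source, finite output alphabets, and a rational $\delta>0$, one can compute an $n_0$ such that the output law of every strategy is within total variation distance $\delta$ of the output law of an $n_0$-sample strategy.
\end{fact}

Thus the distance from a rational target to the closed set of simulable targets can be computed to any accuracy. The statement that this distance is zero is $\Pi^0_1$.

\subsection{An Erasure Source}

Let $\marks=\{-1,1\}\times\mathrm{Sym}(3)$, where $\mathrm{Sym}(3)$ is the group of permutations of three colors. We call the twelve elements of $\marks$ \emph{marks}. Put
\[
\lambda=10^{-10},\qquad p=\frac{1-\lambda}{12},\qquad \eta=\frac1{100}.
\]

\begin{definition}[The source]
The symbol $X_i$ is the \emph{blank} $\bot$ with probability $\lambda$, and is each mark with probability $p$. Independently of $X_i$, we have $Y_i=X_i$ with probability $\eta$, and otherwise $Y_i$ is the \emph{erasure} symbol $\er$.
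\end{definition}

From now on $P$ is this source, and `simulable' means simulated by $P$.

\begin{definition}[Clocks]
A \emph{clock} is an infinite sequence $a(1),a(2),\dots$ of distinct sample indices. It \emph{stops} at the least $t$ for which $X_{a(t)}$ is a mark. It is \emph{seen} if none of $Y_{a(1)},\dots,Y_{a(t)}$ is erased, where $t$ is the stopping time.
\end{definition}

A clock stops at time $t$ on a given mark with probability $\lambda^{t-1}p$. It is seen exactly when the first non-blank symbol among $Y_{a(1)},Y_{a(2)},\dots$ is a mark, so Bob can tell whether it is seen. This happens with probability
\[
\gamma=\sum_{t\ge1}(\eta\lambda)^{t-1}\eta(1-\lambda),\qquad\text{so that}\qquad \gamma=\eta(1-\lambda)+\eta\lambda\gamma .
\]

\subsection{Notation}

For a set $I$ of indices, $X_I$ and $Y_I$ are the corresponding subfamilies of samples. For $f:\mathcal X^n\to\mathbb R$ we write $Tf=\E[f(X)\mid Y]$. We use the orthogonal (Efron--Stein) decomposition $f=\sum_{I}f_I$, in which $\E[f\mid X_J]=\sum_{I\subseteq J}f_I$ for every $J$ \citep[Ch.~8]{ODonnell14}. Conditioning on the set of unerased positions gives
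\begin{equation}\label{eq:spectral}
\E[(Tf)^2]=\sum_I\eta^{|I|}\,\E[f_I^2]\;\le\;(\E f)^2+\eta\Var f .
\end{equation}

\section{Forcing a Clock}\label{sec:clock}

Suppose that Alice reports the first coordinate of the mark on which a clock stops, together with a label of her choosing that depends on the mark and the time. Suppose that Bob gives the same report when the clock is seen, and otherwise abstains. Their outputs pass the test in Figure~\ref{fig:test}. The main result of this section says that there is essentially no other way to pass it.

\begin{figure}[t]
\begin{mdframed}
\[\underline{\textbf{The Clock Test}}\]
Let $\Lambda$ be a finite set. Alice's \emph{reading} $U_j\in\{-1,1\}\times\Lambda$ consists of a \emph{sign} and a \emph{label}. Bob's reading $V_j$ is such a pair or the symbol $*$.
\begin{eqnarray*}
\mathsf{Bal}. & & \text{The sign of }U_j\text{ is uniform}\\
\mathsf{Agree}. & & V_j\in\{U_j,*\}\text{ with probability }1\\
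\mathsf{Rate}. & & V_j\ne *\text{ with probability }\gamma
\end{eqnarray*}
\end{mdframed}
\caption{Three linear conditions on a target.\label{fig:test}}
\end{figure}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $Q$ be simulable, and let $J$ be finite. For $j\in J$, let $U_j$ be a function of $U$ and $V_j$ a function of $V$, such that $(U_j,V_j)$ passes the clock test under $Q$. Then there is a probability space carrying countably many independent samples $(X_i,Y_i)$ from $P$, and a pair $(U,V)$ with law $Q$, such that the following hold for all finite sets $I$ of indices.
\begin{enumerate}[label=(\alph*)]
\item $U$ is independent of $Y_I$ given $X_I$, and $V$ is independent of $X_I$ given $Y_I$.
\item Suppose the event $\{X_I=x,\,Y_I=y\}$ has positive probability, and that two functions satisfy $F(U)=G(V)$ almost surely on it. Then there is a value $c$ such that $F(U)=c$ almost surely on $\{X_I=x\}$, and $G(V)=c$ almost surely on $\{Y_I=y\}$.
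\item For each $j\in J$ there are a clock $a_j$ and maps $r_{j,t}:\marks\to\{-1,1\}\times\Lambda$, for $t\ge1$, each giving both signs to six marks apiece, with the following property. Almost surely $U_j=r_{j,t}(X_{a_j(t)})$, where $t$ is the stopping time of $a_j$. Moreover $V_j=U_j$ if $a_j$ is seen, and $V_j=*$ if it is not.
\end{enumerate}
\end{theorem}

We call such a space a \emph{limit model} of $Q$. We prove the theorem in \S\ref{sec:limit}, after establishing an inequality for finitely many samples.

\subsection{An Extremal Inequality}

Put $K=50$, so that $K\eta=\frac12$. For $z\in[-1,1]$ let $\varphi(z)=\max\{0,\,1-K(1-|z|)\}$. For $f:\mathcal X^n\to[-1,1]$ define the \emph{score} and the \emph{deficit}
\[
S(f)=\E[\varphi(Tf)],\qquad \Delta(f)=\gamma+2|\E f|-S(f).
\]
The score has the following meaning. Suppose that Alice outputs a sign whose conditional mean given $X$ is $f(X)$, and that Bob guesses this sign or abstains. Pay him $1$ for a correct guess and charge him $2K-1$ for a wrong one. Given $Y$, the guess $b$ earns $1-K(1-b\,Tf)$ on average. Hence, whatever Bob does,
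\begin{equation}\label{eq:payoff}
\prob(\text{correct guess})-(2K-1)\,\prob(\text{wrong guess})\le S(f).
\end{equation}

We first show that a function with small deficit is almost determined by one sample.

\begin{lemma}\label{lem:fkn}
Let $f:\mathcal X^n\to[-1,1]$ have $\Delta(f)<\eta\lambda$. Then $|\E f|<\lambda$, and there is an index $i\le n$ with $\E\big[\E[f\mid X_i]^2\big]\ge1-35\sqrt\lambda$.
\end{lemma}

\begin{proof}
Write $\mu=\E f$. For a set $I$ of indices let $L(I)=\sum_{i\in I}\E[f_{\{i\}}^2]$. Put $L=L(\{1,\dots,n\})$ and $H=\sum_{|I|\ge2}\E[f_I^2]$. Since $\varphi(z)\le z^2$, equation \eqref{eq:spectral} gives
\[
S(f)\le\mu^2+\eta L+\eta^2H\le|\mu|+\eta\,\E[f^2]-\eta(1-\eta)H .
\]
As $\gamma\ge\eta(1-\lambda)$, the hypothesis yields
\[
|\mu|+\eta\big(1-\E[f^2]\big)+\eta(1-\eta)H<2\eta\lambda .
\]
So $|\mu|<\lambda$, $1-\E[f^2]<2\lambda$ and $H<3\lambda$. It follows that $L>1-6\lambda$.

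Fix a set $I$. Put $A=\E[f\mid X_I]-\mu$, $B=\E[f\mid X_{I^c}]-\mu$ and $R=f-\mu-A-B$. Then $\E[R^2]\le H$. The variables $A$ and $B$ are independent, centered, and bounded by $2$ in absolute value. Therefore
\begin{align*}
2\,\E[A^2]\,\E[B^2]&=\E\big[\big((\mu+A+B)^2-1\big)AB\big]\le4\,\E\big|(f-R)^2-1\big|\\
&\le4\big(2\lambda+2\sqrt{3\lambda}+3\lambda\big)\le16\sqrt\lambda .
\end{align*}
Thus $L(I)\,L(I^c)\le8\sqrt\lambda$. The two factors sum to $L$, so one of them is at most $17\sqrt\lambda$.

Take the least $i$ with $L(\{1,\dots,i\})>17\sqrt\lambda$. Both $L(\{1,\dots,i-1\})$ and $L(\{i+1,\dots,n\})$ are at most $17\sqrt\lambda$. Hence $L(\{i\})\ge L-34\sqrt\lambda\ge1-35\sqrt\lambda$, which implies the claim.
\end{proof}

The next lemma removes this sample. Given $f$ and an index $i$, write $f_s$ for the function of the other $n-1$ samples obtained by setting $X_i=s$, where $s$ is a mark or $\bot$. Call a map $\sigma:\marks\to\{-1,1\}$ \emph{balanced} if $\sum_s\sigma(s)=0$.

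\begin{lemma}\label{lem:peel}
Let $f:\mathcal X^n\to[-1,1]$ have $\Delta(f)<\eta\lambda$. Then there are an index $i\le n$ and a balanced $\sigma$ such that
\[
\Delta(f)\ge\frac D6+\eta\lambda\,\Delta(f_\bot),\qquad\text{where}\quad D=p\sum_{s\in\marks}\big(1-\sigma(s)\,\E f_s\big).
\]
\end{lemma}

\begin{proof}
Take $i$ from Lemma~\ref{lem:fkn}, and let $\sigma(s)$ be the sign of $\E f_s$. Put
\[
g_s=1-\sigma(s)f_s,\qquad d_s=\E g_s,\qquad g=p\sum_{s\in\marks}g_s .
\]
The functions $g_s$ and $g$ take values in $[0,2]$, and $\E g=D$. Since $d_s=1-|\E f_s|\le1-(\E f_s)^2$, Lemma~\ref{lem:fkn} gives $D\le35\sqrt\lambda$. As $p>1/13$, we have $D\le\eta$ and $d_s\le D/p\le\eta$ for every mark $s$.

Averaging over $X_i$ gives the function
\begin{equation}\label{eq:average}
\bar f=p\sum_{s\in\marks}f_s+\lambda f_\bot=p\sum_{s\in\marks}\sigma(s)-p\sum_{s\in\marks}\sigma(s)g_s+\lambda f_\bot .
\end{equation}
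Taking expectations, $p\,|\sum_s\sigma(s)|\le|\E f|+D+\lambda<p$. So $\sigma$ is balanced, and \eqref{eq:average} yields
\begin{equation}\label{eq:twobounds}
|\bar f|\le g+\lambda,\qquad\qquad\lambda\,|\E f_\bot|\le|\E f|+D .
\end{equation}
Conditioning on $Y_i$ splits the score into three terms:
\begin{equation}\label{eq:split}
S(f)=\eta p\sum_{s\in\marks}S(f_s)+(1-\eta)\,S(\bar f)+\eta\lambda\,S(f_\bot).
\end{equation}
We bound them in turn.

\emph{Bob sees a mark.} For $z\in[0,2]$ we have
\[
1-\varphi(1-z)\ge Kz-\tfrac14K^2z^2 .
\]
Indeed, for $z\le1$ the left side is $\min\{1,Kz\}$, and for $z>1$ the right side is negative. Apply this with $z=Tg_s$. By \eqref{eq:spectral} and $\Var g_s\le2d_s$, we have $\E[(Tg_s)^2]\le d_s^2+2\eta d_s\le3\eta d_s$. Therefore
\[
1-S(f_s)\ge Kd_s\big(1-\tfrac34K\eta\big)=\tfrac58Kd_s .
\]
The first term of \eqref{eq:split} is thus at most $\eta(1-\lambda)-\frac5{16}D$.

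\emph{Bob sees an erasure.} If $\varphi(T\bar f)>0$ then $|T\bar f|>1-1/K$, and so $Tg>\frac12$ by \eqref{eq:twobounds}. Using \eqref{eq:spectral} again,
\[
S(\bar f)\le\prob\big(Tg>\tfrac12\big)\le4\,\E[(Tg)^2]\le4\big(D^2+2\eta D\big)\le12\eta D .
\]

\emph{Bob sees a blank.} By the definition of the deficit and \eqref{eq:twobounds},
\[
\eta\lambda\,S(f_\bot)\le\eta\lambda\gamma+2\eta|\E f|+2\eta D-\eta\lambda\,\Delta(f_\bot).
\]

Adding the three bounds and using $\gamma=\eta(1-\lambda)+\eta\lambda\gamma$, we obtain
\[
S(f)\le\gamma+2\eta|\E f|-\big(\tfrac5{16}-14\eta\big)D-\eta\lambda\,\Delta(f_\bot).
\]
Since $\frac5{16}-14\eta>\frac16$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:list}
Every $f:\mathcal X^n\to[-1,1]$ has $\Delta(f)\ge0$. Suppose that $\Delta(f)<(\eta\lambda)^N$, and that Alice outputs a sign with conditional mean $f(X)$. Then there are distinct indices $i_1,\dots,i_N$ and balanced maps $\sigma_1,\dots,\sigma_N$ such that, for each $t\le N$,
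\[
\prob\big(X_{i_1}=\dots=X_{i_{t-1}}=\bot,\ X_{i_t}\in\marks,\ \text{the sign is not }\sigma_t(X_{i_t})\big)\le3\eta^{1-t}\Delta(f).
\]
\end{corollary}

\begin{proof}
The first claim follows by induction on $n$. Either $\Delta(f)\ge\eta\lambda$, or Lemma~\ref{lem:peel} applies, in which case $n\ge1$ and $\Delta(f)\ge\eta\lambda\,\Delta(f_\bot)\ge0$.

For the second, apply Lemma~\ref{lem:peel} to $f$, then to $f_\bot$, and so on. The function treated at step $t\le N$ has deficit at most $(\eta\lambda)^{1-t}\Delta(f)<\eta\lambda$, so the process can continue. The quantity $D$ at that step is at most $6(\eta\lambda)^{1-t}\Delta(f)$. The displayed probability equals $\lambda^{t-1}D/2$.
\end{proof}

\subsection{Passing to the Limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take strategies whose outputs $(U^k,V^k)$ converge in law to $Q$. Let $f^k_j$ be the conditional mean of the sign of $U^k_j$ given Alice's samples. By $\mathsf{Bal}$, $\E f_j^k\to0$. By $\mathsf{Agree}$, $\mathsf{Rate}$ and \eqref{eq:payoff}, $\liminf_kS(f^k_j)\ge\gamma$. Hence $\Delta(f^k_j)\to0$. Corollary~\ref{cor:list} supplies indices $i^k_{j,t}$ and balanced maps $\sigma^k_{j,t}$ for all $j\in J$ and $t\le N_k$, where $N_k\to\infty$.

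By a diagonal argument, pass to a subsequence along which each $\sigma^k_{j,t}$ is eventually equal to some $\sigma_{j,t}$, and each equation $i^k_{j,t}=i^k_{j',t'}$ is eventually true or eventually false. Identify the pairs $(j,t)$ and $(j',t')$ in the former case. The equivalence classes will be our sample indices, and we let $a_j(t)$ be the class of $(j,t)$. Each $a_j$ is injective.

For large $k$, a finite set $I$ of classes names distinct samples of the $k$th strategy. Pass to a further subsequence along which the law of $(X_I,Y_I,U^k,V^k)$ converges for every finite $I$. The limits are consistent, so Kolmogorov's extension theorem gives a joint law for independent samples from $P$ and a pair $(U,V)$ with law $Q$.

\emph{Part (a).} These conditional independences hold for each strategy. They are polynomial identities among finitely many probabilities, so they hold in the limit.

\emph{Part (b).} This is Witsenhausen's \citeyearpar{Witsenhausen75} argument. By treating one value at a time, we may assume that $F$ and $G$ take values in $\{0,1\}$. Condition the $k$th strategy on $X_I=x$ and $Y_I=y$. What remains is a strategy on the other samples. By \eqref{eq:spectral} and the Cauchy--Schwarz inequality,
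\[
\Cov\big(F(U^k),G(V^k)\big)\le\sqrt{\eta\,\Var F(U^k)\,\Var G(V^k)}
\]
under this conditioning. In the limit $F(U)=G(V)$, so their common conditional variance is at most $\sqrt\eta$ times itself, and vanishes. Thus both equal a constant $c$ on $\{X_I=x,Y_I=y\}$. Part (a) extends this to $\{X_I=x\}$ for $F(U)$, and to $\{Y_I=y\}$ for $G(V)$.

\emph{Part (c).} By Corollary~\ref{cor:list}, the sign of $U_j$ is almost surely $\sigma_{j,t}(X_{a_j(t)})$, where $t$ is the stopping time of $a_j$.

Next consider Bob. Fix $t$, let $I=\{a_j(1),\dots,a_j(t)\}$, and condition on $Y_I=(\bot,\dots,\bot,\er)$. By (a), $V_j$ is then independent of $X_{a_j(t)}$. With positive probability this sample is a mark to which $\sigma_{j,t}$ gives the sign $1$, and likewise for $-1$. So $\mathsf{Agree}$ forces $V_j=*$. This shows that $V_j=*$ almost surely when $a_j$ is not seen. The clock is seen with probability $\gamma$, so $\mathsf{Rate}$ and $\mathsf{Agree}$ force $V_j=U_j$ almost surely when it is seen.

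Finally, for a mark $s$, we now have $U_j=V_j$ almost surely on the event $X_I=Y_I=(\bot,\dots,\bot,s)$. By (b), $U_j$ is almost surely constant on $\{X_I=(\bot,\dots,\bot,s)\}$. Call this constant $r_{j,t}(s)$. Its sign is $\sigma_{j,t}(s)$.
\end{proof}

\subsection{Writing on a Clock}

In a limit model, the event that $U_j$ has label $\alpha$ is a disjoint union of events of known probability. If $r_{j,t}$ gives the label $\alpha$ to $k_t$ marks, then
\begin{equation}\label{eq:digits}
\prob(U_j\text{ has label }\alpha)=p\sum_{t\ge1}k_t\lambda^{t-1},\qquad k_t\in\{0,\dots,12\}.
\end{equation}
Since $12\lambda/(1-\lambda)<1$, the sum determines every digit $k_t$. A single equality of probabilities therefore controls infinitely many labels.

\begin{lemma}\label{lem:labels}
Let $\tau(1),\tau(2),\dots$ be a sequence in $\Lambda$. Suppose that under $Q$ the label of $U_j$ has the law of $\tau(t)$, where $t$ is the stopping time of a clock. Then in any limit model, $r_{j,t}$ gives the label $\tau(t)$ to every mark.
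\end{lemma}

\begin{proof}
By hypothesis, \eqref{eq:digits} holds with the digits $k_t=12$ when $\tau(t)=\alpha$, and $k_t=0$ otherwise. The digits are unique.
\end{proof}

\begin{corollary}\label{cor:cantor}
For output alphabets of sizes $4$ and $5$, the set of targets that $P$ simulates is not semialgebraic.
\end{corollary}

\begin{proof}
Take $\Lambda=\{0,1\}$, and let the outputs be a single pair of readings. Consider the probability of the label $1$, as $Q$ ranges over the simulable targets that pass the clock test. Every value has the form \eqref{eq:digits}. Every sequence of digits occurs, since the parties can run a clock and truncate it. So a linear image of a linear section of the simulable set is a Cantor set. A semialgebraic subset of the line, however, is a finite union of points and intervals.
\end{proof}

\section{Forcing a Grid}\label{sec:grid}

We now use two independent clocks as the axes of a grid. Alice will know a square of the grid. Bob will know a corner of that square, but not always which of the adjoining squares is hers.

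\subsection{Independence and Order}

We need two facts about how the clocks of a limit model fit together. The first turns a statement of independence into a product structure.

\begin{lemma}\label{lem:disjoint}
Suppose that the events $V_j\ne*$ and $V_{j'}\ne*$ are independent under $Q$. Then in any limit model the clocks $a_j$ and $a_{j'}$ have no index in common.
\end{lemma}

\begin{proof}
Let $Z_i$ record whether $Y_i$ is an erasure, a blank, or a mark, and order these three values as listed. The event $E$ that $a_j$ is seen is increasing in the independent variables $Z_i$. So is the corresponding event $E'$ for $a_{j'}$.

Suppose that $i=a_j(t)=a_{j'}(t')$. By Harris's \citeyearpar{Harris60} inequality, increasing events in independent, totally ordered variables are nonnegatively correlated. Applying this conditionally on $Z_i$,
\[
\prob(E\cap E')-\prob(E)\,\prob(E')\ge\Cov\big(\prob(E\mid Z_i),\,\prob(E'\mid Z_i)\big).
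\]
Both conditional probabilities are nondecreasing in $Z_i$. Between an erasure and a mark they increase by $(\eta\lambda)^{t-1}$ and $(\eta\lambda)^{t'-1}$ respectively. So the covariance is positive. By Theorem~\ref{thm:rigid}(c), this contradicts the hypothesis.
\end{proof}

The second fact will give us the successor relation. For $\varepsilon\in\{0,1\}$, the \emph{$\varepsilon$-blocks} are the sets $\{i,i+1\}\setminus\{0\}$ with $i\ge0$ and $i\equiv\varepsilon\pmod 2$. Thus the $0$-blocks are $\{1\},\{2,3\},\dots$ and the $1$-blocks are $\{1,2\},\{3,4\},\dots$. Let $\pi_\varepsilon$ be the permutation of the positive integers that reverses each $\varepsilon$-block. Two clocks related by $\pi_\varepsilon$ satisfy the following condition, with either of them in the first role:
\begin{center}
\begin{tabular}{l p{0.74\textwidth}}
$\mathsf{Swap}_\varepsilon$. & If one clock is seen and its stopping time is last in its $\varepsilon$-block, then the other is seen and its stopping time is first in its $\varepsilon$-block.
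\end{tabular}
\end{center}

\begin{lemma}\label{lem:swap}
If clocks $a$ and $b$ almost surely satisfy $\mathsf{Swap}_\varepsilon$ in both directions, then $b=a\circ\pi_\varepsilon$.
\end{lemma}

\begin{proof}
We argue by induction on blocks. Let the next block have first element $t$ and last element $t'$. By induction, $a$ and $b$ use the same set of indices at the times before $t$.

With positive probability, Bob sees blanks at $a(1),\dots,a(t'-1)$, a mark at $a(t')$, and erasures at all other indices among $b(1),\dots,b(t')$. On this event $a$ is seen and stops at $t'$. So $b$ is seen, and stops at a time $u$ that is first in its block. We have $u\ge t$, because $b(1),\dots,b(t-1)$ show blanks. We have $u\le t'$, because at most $t'-1$ of $b(1),\dots,b(t')$ show blanks. Hence $u=t$. Then $b(t)$ shows a mark, so $b(t)=a(t')$. By symmetry, $a(t)=b(t')$.
\end{proof}

\subsection{An Undecidable Coloring Problem}

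Let $\Lambda=\{0,1\}\times\{\triangleright,0,1,\sqcup\}$. For a binary word $w$, write $z_1z_2\cdots$ for the infinite word $\triangleright\,w\sqcup\sqcup\cdots$, and put
\[
\tau_w(t)=(t\bmod2,\;z_t).
\]
This label reveals the parity of $t$ and whether $t=1$. In particular, it reveals whether $t$ is first or last in its $\varepsilon$-block.

\begin{definition}[Graph schemes]
A \emph{graph scheme} consists of a finite set $W$ and, for each pair $\alpha,\beta\in\Lambda$, a loopless graph $\Gamma_{\alpha,\beta}$ on the set $W\times\{0,1\}^2$ of \emph{questions}.

A \emph{square} is a pair $\mathbf t=(t_1,t_2)$ of positive integers. Its \emph{corners} are the pairs $(i_1,i_2)$ with $i_d\in\{t_d-1,t_d\}$. For a question $q=(v,\varepsilon_1,\varepsilon_2)$, let $\xi(\mathbf t,q)=(v,i_1,i_2)$, where $(i_1,i_2)$ is the corner with $i_d\equiv\varepsilon_d\pmod2$.

The infinite graph $\Gamma_w$ has vertex set $W\times\{0,1,2,\dots\}^2$. It joins $\xi(\mathbf t,q)$ to $\xi(\mathbf t,q')$ whenever $qq'$ is an edge of $\Gamma_{\tau_w(t_1),\tau_w(t_2)}$.
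\end{definition}

The following is a routine combination of computation tableaux with coloring gadgets, in the manner of \cite{Burr84}.

\begin{lemma}\label{lem:color}
There is a graph scheme, with $|W|$ a power of two, for which the set of words $w$ such that $\Gamma_w$ is $3$-colorable is $\Pi^0_1$-hard.
\end{lemma}

\begin{proof}
Fix a Turing machine whose set of non-halting inputs is $\Pi^0_1$-complete. It starts on the tape $z_1z_2\cdots$, scanning $\triangleright$, and never moves left of that cell. Let $z(i,n)$ describe cell $i$ at time $n$, including the state if the head is there, and let $z(0,n)$ be a fixed wall symbol. At the grid point $(i,n)$ store the pair $(z(i,n),z(i+1,n))$.

Impose the following conditions on the pairs stored at the corners of each square $\mathbf t$:
\begin{itemize}[nosep]
\item horizontally adjacent pairs overlap correctly, and no halting state occurs;
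\item $z(t_1,t_2)$ follows by the machine's rule from $z(t_1-1,t_2-1)$, $z(t_1,t_2-1)$ and $z(t_1+1,t_2-1)$;
\item if $t_1=1$, the entries in column $0$ are walls;
\item if $t_2=1$, then $z(t_1,0)$ is the initial content of cell $t_1$.
\end{itemize}
These conditions depend only on $\tau_w(t_1)$ and $\tau_w(t_2)$. They can be met at all squares exactly when the machine runs forever on $w$.

Now place at each grid point a triangle with vertices named true, false and neutral. Add vertices, adjacent to neutral, for the bits of the stored pair. Within each square, join triangle vertices at different corners whenever their names differ. This forces all triangles to be colored alike.

The conditions at a square form a Boolean formula in the bits at its corners. By the standard reduction of satisfiability to $3$-coloring \citep{GJS76}, there is a finite gadget to which a coloring of the triangle and the bits extends exactly when the formula holds. Place the auxiliary vertices of this gadget at the corner $(t_1,t_2)$, so that no two squares share any. Since labels reveal parities, these instructions define graphs $\Gamma_{\alpha,\beta}$. Finally, pad $W$ with unused names.
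\end{proof}

Fix this scheme, and identify its questions with $\{-1,1\}^\ell$.

\subsection{The Target}

We define a target $Q_w$ by an ideal experiment with infinitely many samples. It uses the following clocks:
\begin{itemize}
\item for each direction $d\in\{1,2\}$, an \emph{axis clock} $\mathsf a_d$, and two \emph{swapped clocks} $\mathsf a_d^\varepsilon=\mathsf a_d\circ\pi_\varepsilon$ for $\varepsilon\in\{0,1\}$;
\item for each \emph{slot} $h\in\{1,2\}$, a list of $\ell$ \emph{question clocks};
\item one \emph{mask clock}.
\end{itemize}
The three clocks of one direction form a \emph{group}, and every other clock is a group by itself. Different groups use disjoint sets of samples.

\paragraph{Readings.} If a clock stops at time $t$ on the mark $(b,\rho)$, Alice's reading is $(b,\tau_w(t))$. Bob's reading is the same if the clock is seen, and $*$ otherwise.

The signs of the question clocks give Alice two questions $q_1$ and $q_2$, and the axis clocks give her two labels $\alpha$ and $\beta$. Her readings are \emph{relevant} if $q_1=q_2$, or if $q_1q_2$ is an edge of $\Gamma_{\alpha,\beta}$.

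Bob's readings \emph{settle} slot $h$ if they differ from $*$ for the mask clock, for all question clocks of slot $h$, and for $\mathsf a_1^{\varepsilon_1}$ and $\mathsf a_2^{\varepsilon_2}$, where $q_h=(v,\varepsilon_1,\varepsilon_2)$. The least settled slot, if there is one, is \emph{active}.

\paragraph{Colors.} Given the readings, draw a pair $(c_1,c_2)$ of colors. It is uniform among the three equal pairs if $q_1=q_2$, and uniform among the six unequal pairs otherwise. Alice outputs all her readings, together with $(c_1,c_2)$ if they are relevant. Bob outputs all his readings, together with $c_h$ if slot $h$ is active. Let $Q_w$ be the law of these outputs.

\begin{fact}\label{fact:rational}
The output alphabets do not depend on $w$. The target $Q_w$ is rational and computable from $w$.
\end{fact}

\begin{proof}
The first claim is clear. The readings of one group are computed by a finite automaton that scans its samples in order. It stores the readings found so far, the previous sample, the parity of the time, and the time itself up to $|w|+3$. It finishes almost surely. The law of the readings is thus given by the absorption probabilities of a finite Markov chain with rational transitions, which we obtain by solving a linear system. Different groups are independent, and the colors have rational conditional probabilities.
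\end{proof}

\subsection{Completeness and Soundness}

The ideal experiment is not a strategy, since its colors are drawn jointly. A coloring of $\Gamma_w$ is exactly what the parties need in order to draw them locally.

\begin{lemma}\label{lem:complete}
If $\Gamma_w$ is $3$-colorable, then $Q_w$ is simulable.
\end{lemma}

\begin{proof}
Let $\chi$ be a proper coloring. The parties compute their readings as in the ideal experiment. Let $\mathbf t$ be the pair of stopping times of the axis clocks, and let $(b,\rho)$ be the mark on which the mask clock stops. They use the colors
\[
c_h=\rho\big(\chi(\xi(\mathbf t,q_h))\big).
\]

Alice can compute both. Suppose that slot $h$ is active, with $q_h=(v,\varepsilon_1,\varepsilon_2)$. Then Bob knows $\rho$ and $q_h$. He also knows the block $\{i,i+1\}\setminus\{0\}$, with $i\equiv\varepsilon_d$, in which $\mathsf a_d^{\varepsilon_d}$ stops. The earlier blocks are blank and this one contains a mark, so $t_d\in\{i,i+1\}$. Hence $i$ is the $d$th grid coordinate of $\xi(\mathbf t,q_h)$, and Bob can compute $c_h$.

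The permutation $\rho$ is uniform, and independent of $\mathbf t$ and of all the readings. If Alice's readings are relevant, the two vertices are equal or adjacent according as $q_1=q_2$ or not. So $(c_1,c_2)$ has the prescribed conditional law. If they are not relevant, the only color that can be output is Bob's, and it is uniform, as prescribed. The outputs therefore have law $Q_w$.

Each party almost surely inspects finitely many samples. Truncating to a growing finite set of samples gives strategies whose laws converge to $Q_w$.
\end{proof}

\begin{lemma}\label{lem:sound}
If $Q_w$ is simulable, then $\Gamma_w$ is $3$-colorable.
\end{lemma}

\begin{proof}
Every pair of readings passes the clock test under $Q_w$. Take a limit model, and give its clocks the same names as in the ideal experiment. Any property of the outputs that holds almost surely in the ideal experiment also holds almost surely here.

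By Lemma~\ref{lem:labels}, every clock that stops at time $t$ has label $\tau_w(t)$. So $\mathsf{Swap}_\varepsilon$ is a property of Bob's readings, and Lemma~\ref{lem:swap} gives $\mathsf a_d^\varepsilon=\mathsf a_d\circ\pi_\varepsilon$. By Lemma~\ref{lem:disjoint}, different groups use disjoint sets of indices.

Fix $N\ge1$. Let $I$ consist of the first $N+1$ indices of each axis clock, and the first index of each question clock and of the mask clock. These indices are distinct. Fix a mark $s_0$. For each question clock $j$ and each sign, fix a mark to which $r_{j,1}$ gives that sign. Using these marks, we can \emph{spell} any question on the first samples of either slot.

For a square $\mathbf t$ with $t_1,t_2\le N$ and questions $q_1,q_2$, define a value $x(\mathbf t,q_1,q_2)$ of $X_I$ as follows:
\begin{itemize}[nosep]
\item axis $d$ has blanks at the times before $t_d$, and $s_0$ from time $t_d$ on;
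\item slots $1$ and $2$ spell $q_1$ and $q_2$, and the mask clock has $s_0$.
\end{itemize}
Given this value, Alice's questions are almost surely $q_1$ and $q_2$, and her axis labels are $\tau_w(t_1)$ and $\tau_w(t_2)$.

For a vertex $\xi=(v,i_1,i_2)$ with $i_1,i_2\le N$ and a slot $h$, put $\varepsilon_d=i_d\bmod2$. Define a value $y(\xi,h)$ of $Y_I$ as follows:
\begin{itemize}[nosep]
\item axis $d$ has blanks at the times before $i_d$, and $s_0$ at time $i_d+1$;
\item slot $h$ spells $(v,\varepsilon_1,\varepsilon_2)$, and the mask clock has $s_0$;
\item everything else is erased.
\end{itemize}
The clock $\mathsf a_d^{\varepsilon_d}$ visits the times before $i_d$ and then the time $i_d+1$, so it is seen. The question clocks of the other slot are not seen. Given this value, slot $h$ is therefore almost surely active.

Call $(\mathbf t,q_1,q_2)$ \emph{admissible} if $t_1,t_2\le N$ and either $q_1=q_2$ or $q_1q_2$ is an edge of $\Gamma_{\tau_w(t_1),\tau_w(t_2)}$. Take an admissible triple and a slot $h$, and let $\xi=\xi(\mathbf t,q_h)$. Since $t_d-1\le i_d\le t_d$, the value $y(\xi,h)$ is obtained from $x(\mathbf t,q_1,q_2)$ by erasures. So the two values occur together with positive probability. When they do, Alice's readings are relevant and slot $h$ is active, so her $h$th color almost surely equals Bob's color.

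By Theorem~\ref{thm:rigid}(b), Bob's color is almost surely constant on $\{Y_I=y(\xi,h)\}$. This constant depends only on $\xi$ and $h$; call it $\chi_h(\xi)$. By the same theorem, Alice's colors on $\{X_I=x(\mathbf t,q_1,q_2)\}$ are almost surely
\[
\chi_1\big(\xi(\mathbf t,q_1)\big)\qquad\text{and}\qquad\chi_2\big(\xi(\mathbf t,q_2)\big).
\]
Under $Q_w$ these two colors are equal when $q_1=q_2$, which shows that $\chi_1=\chi_2$. They differ when $q_1q_2$ is an edge. So $\chi_1$ properly colors the part of $\Gamma_w$ contributed by the squares with $t_1,t_2\le N$.

As $N$ was arbitrary, every finite subgraph of $\Gamma_w$ is $3$-colorable. By compactness, so is $\Gamma_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Fact~\ref{fact:rational} and Lemmas~\ref{lem:complete} and \ref{lem:sound}, the map $w\mapsto Q_w$ is a many-one reduction from the problem of Lemma~\ref{lem:color} to simulability by $P$, with fixed output alphabets. So simulability is $\Pi^0_1$-hard. It is in $\Pi^0_1$ by Fact~\ref{fact:gap}.
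\end{proof}

\section{Summary: With and Without a Gap}\label{sec:summary}

With a gap, a computable number of samples suffices and the problem reduces to real algebra. Without one, the full unboundedness of the sample stream comes into play. A failure of the coloring far out in the grid affects only events of very small probability, so for any given gap the two cases may look alike. Exact membership is sensitive to every such failure.

Two consequences are immediate for the source and alphabets of Theorem~\ref{thm:main}. First, the simulable rational targets are not recursively enumerable, so no effective proof system proves exactly the true claims of simulability. Second, no computable function of a non-simulable rational target gives a positive lower bound on its distance from the simulable region. Together with Fact~\ref{fact:gap}, such a bound would decide the problem. The gap in the earlier algorithms therefore cannot be removed, whatever running time is allowed.

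\section{Conclusion and Open Questions}\label{sec:conclusion}

In probability logic, adding independence to additive reasoning raises complexity from $\mathsf{NP}$ to the existential theory of the reals. In non-interactive simulation the supply of independent events is unlimited, and the same combination leads to undecidability. Our construction leaves several natural cases untouched.
\begin{itemize}
\item Our output alphabets are fixed but large. Is simulability decidable for binary outputs, the case studied by \cite{GKS16}?
\item The condition $\mathsf{Agree}$ relies on zeros in the source. Does Theorem~\ref{thm:main} hold for a source of full support?
\item We have used the standard definition, which allows vanishing error. One can instead ask whether some finite number of samples produces the target exactly. Our reduction says nothing about this $\Sigma^0_1$ problem, since by Corollary~\ref{cor:list} no finite strategy passes the clock test. Is it also undecidable?
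\end{itemize}

\end{document}
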